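\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathcal X_L}
\newcommand{\Xh}{\widehat{\mathcal X}_L}
\newcommand{\cS}{\mathcal S}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Homotopy type of the space of Anosov diffeomorphisms]{The homotopy type of the space of Anosov diffeomorphisms of a torus}
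\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a hyperbolic automorphism of the $n$-torus, and assume that $n$ and the stable and unstable dimensions are different from $4$. We show that the space of Anosov diffeomorphisms homotopic to $L$ satisfies an $h$-principle which fails only at the periodic orbits. A finite cover of this space fibers over a space of formal solutions given by smoothing theory. The homotopy groups of the fiber are direct sums, over all periodic orbits, of the homotopy groups of explicit spaces of discs. This classifies Anosov diffeomorphisms up to deformation. It also determines which isotopy classes contain one, answering a question of Farrell and Gogolev for these tori. Finally, it yields an Anosov diffeomorphism of the standard $22$-torus whose stable and unstable bundles are non-trivial.
\end{abstract}
\maketitle

\section{Introduction}

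A diffeomorphism $f$ of a closed manifold is \emph{Anosov} if the tangent bundle is the sum of two invariant subbundles, one uniformly contracted and the other uniformly expanded by the iterates of $Df$. The basic examples are the automorphisms $L\in GL(n,\Z)$ of the torus $M=\R^n/\Z^n$ with no eigenvalue of modulus one. We fix such an $L$. Let $\R^n=E^u\oplus E^s$ be the splitting into its expanding and contracting subspaces, of dimensions $u$ and $s$. Let $\X$ be the space of $C^\infty$ Anosov diffeomorphisms of $M$ homotopic to $L$. The Anosov property is $C^1$-open, so the $C^r$ versions of this space, $r\ge1$, have the same weak homotopy type. We write $\Top_0(M)$ and $\Diff_0(M)$ for the groups of homeomorphisms and diffeomorphisms homotopic to the identity.

By theorems of Franks and Manning~\cite{Fr,Ma}, every $f\in\X$ equals $hLh^{-1}$ for some $h\in\Top_0(M)$. So all members of $\X$ have the same topological dynamics, and the problem is to understand how they can be deformed into each other. Farrell and Gogolev~\cite{FG14} proved that $\X$ is homotopy equivalent to $M$ when $n=2$. For large $n$ they showed that the smooth conjugates of $L$ already give infinitely many components and large higher homotopy groups. They left open whether there are further components, and they asked which isotopy classes contain an Anosov diffeomorphism. Anosov diffeomorphisms of exotic tori were constructed in~\cite{FJ78,FG12}. Recently Gu and Shi~\cite{GS} found the homotopy type of each component of the space of transitive Anosov flows on a $3$-manifold.

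The low-dimensional results in these papers deform Jacobians along one-dimensional invariant foliations, following Cawley~\cite{Ca}. The high-dimensional results exhibit particular homotopy classes, but give no criterion for two Anosov diffeomorphisms to be connected. Our aim is a description of the whole homotopy type.

It is convenient to pass from diffeomorphisms to smooth structures. Let $\Xh$ be the space of pairs $(f,h)\in\X\times\Top_0(M)$ with $f=hLh^{-1}$. The only elements of $\Top_0(M)$ that commute with $L$ are the translations by its fixed points~\cite{Wa}. Together with structural stability, this shows that $\Xh\to\X$ is a regular covering of degree $|\det(L-I)|$.

A \emph{smoothing} is a $C^\infty$ structure on the topological manifold $M$. A family of smoothings over a polyhedron $B$ is an atlas of fiber-preserving charts on $B\times M$ whose transition maps are smooth on fibers, with all fiberwise derivatives continuous. Families over simplices form a Kan complex $\Sm(M)$. All spaces of smoothings will be understood in this way, and topological spaces are replaced by their singular complexes when necessary. Let $\cS_L\subset\Sm(M)$ consist of the smoothings in which $L$ is an Anosov diffeomorphism. Pulling back the standard smoothing by $h$ gives a pullback square
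\[
\begin{CD}
\Xh @>>> \cS_L\\
@VVV @VVV\\
\Top_0(M) @>>> \Sm(M).
\end{CD}
\tag{$*$}
\]
The lower arrow is a fibration with fiber $\Diff_0(M)$, by Fact~\ref{f:iso} below. Thus the dynamical part of the problem is to determine $\cS_L$. This space also accounts for the Anosov diffeomorphisms of exotic tori that are conjugate to $L$.

\section{Results}

The answer has a global part and a local part. We begin with the global one.

For a vector space $E$ of dimension $d$, let $Y(E)$ be the space of germs at $0$ of smoothings of $E$. This is a model for $Y_d=\Top(d)/O(d)$, based at the linear smoothing. It is contractible for $d\le3$, and $Y_d\to\Top/O$ is $(d+2)$-connected for $d\ge5$; see~\cite[Essay~V]{KS} and~\cite{Ha}. In particular $Y_d$ is simply connected when $d\ne4$.

For $E=E^u$, $E^s$ or $\R^n$, the map $L$ acts on $M\times Y(E)$. This defines a bundle with fiber $Y(E)$ over the mapping torus $M_L$. Let $\Gamma(E)$ be its space of sections. Equivalently, $\Gamma(E)$ is the space $\Map(M,Y(E))^{hL}$ of homotopy fixed points, that is, of paths from a map to its image under $L$. Put
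\[
\Gamma_L=\Gamma(E^u)\times\Gamma(E^s).
\]
The product of germs defines the \emph{Whitney sum} $\Gamma_L\to\Gamma(\R^n)$.

If $\sigma\in\cS_L$, then the cosets of $E^u$ and $E^s$ are the unstable and stable manifolds of $L$, so they inherit smoothings from $\sigma$. Pull these back by $a\mapsto x+a$ and $b\mapsto x+b$, where $a\in E^u$, $b\in E^s$ and $x\in M$. This defines the \emph{scanning map} $\cS_L\to\Gamma_L$. Scanning along all of $\R^n$ similarly gives $\Sm(M)\to\Map(M,Y(\R^n))$.

For the local part, let $A_\pm=\mathrm{diag}(\pm2,2,\dots,2)$ act on $\R^d$, and let $\D^d$ be the closed unit disc. Define the space of \emph{trapping discs}
\[
\N_d^\pm=\{\delta\in\Emb(\D^d,\R^d):\ \delta(0)=0,\ D\delta(0)=I,\ \delta(\D^d)\subset\inte A_\pm\delta(\D^d)\},
\]
based at the inclusion. For a periodic orbit $\gamma$ of $L$ of least period $k$, put
\[
\N_\gamma=\N_\gamma^u\times\N_\gamma^s=\N_u^\pm\times\N_s^\pm,
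\]
where the signs are those of $\det L^k|_{E^u}$ and $\det L^k|_{E^s}$. The symbol $\bigoplus$, applied to groups or pointed sets, denotes the tuples with only finitely many non-trivial entries.

\begin{theorem}\label{t:main}
Assume that $u,s\ne4$. The scanning map $\cS_L\to\Gamma_L$ has the following properties.
\begin{enumerate}
\item It is surjective on $\pi_0$, and surjective on $\pi_1$ at every base point.
\item If $F$ is its homotopy fiber through any base point, then
\[
\pi_j(F)\cong\bigoplus_\gamma\pi_j(\N_\gamma)\qquad\text{for all } j\ge0,
\]
where $\gamma$ ranges over all periodic orbits of $L$.
\end{enumerate}
Consequently $\pi_0(\cS_L)$ is in bijection with $\pi_0(\Gamma_L)\times\bigoplus_\gamma\pi_0(\N_\gamma)$.
\end{theorem}

Define the space $\mathcal F_L$ of \emph{formal Anosov diffeomorphisms} as the homotopy pullback of
\[
\Top_0(M)\longrightarrow\Map(M,Y(\R^n))\longleftarrow\Gamma_L .
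\]
The left arrow scans the pullback of the standard smoothing. The right arrow is the Whitney sum followed by restriction to $M\subset M_L$.

\begin{theorem}\label{t:X}
Assume that $n,u,s\ne4$. Scanning defines a map $\Xh\to\mathcal F_L$ with properties \textup{(1)} and \textup{(2)}. In particular there is an exact sequence
\[
\cdots\to\pi_{j+1}(\mathcal F_L)\to\bigoplus_\gamma\pi_j(\N_\gamma)\to\pi_j(\Xh)\to\pi_j(\mathcal F_L)\to\cdots,
\]
and $\pi_0(\Xh)$ is in bijection with $\pi_0(\mathcal F_L)\times\bigoplus_\gamma\pi_0(\N_\gamma)$.
\end{theorem}

We give two applications. Let $f$ be a diffeomorphism of $M$, let $h\in\Top_0(M)$, and suppose that a path of homeomorphisms joins $f$ to $hLh^{-1}$. If $\sigma$ is the pullback of the standard smoothing by $h$, this gives a path of smoothings from $\sigma$ to $L_*\sigma$. Its scan defines a class in $\pi_0\Gamma(\R^n)$.

\begin{cor}\label{c:iso}
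Assume that $n,u,s\neq4$. A diffeomorphism $f$ homotopic to $L$ is smoothly isotopic to an Anosov diffeomorphism if and only if there are $h$ and a path as above whose class is a Whitney sum. If $n\ge6$ and $\min(u,s)=1$, this holds if and only if $f$ is topologically isotopic to $hLh^{-1}$ for some $h\in\Top_0(M)$.
\end{cor}

\begin{cor}\label{c:bundle}
The standard torus of dimension $22$ has a $C^\infty$ Anosov diffeomorphism whose stable and unstable bundles are both non-trivial vector bundles.
\end{cor}

The proofs treat the two foliations separately. We call the cosets of $E^u$ in $M$ \emph{leaves}. A \emph{leafwise smoothing} is an atlas of foliation charts whose transition maps are smooth along plaques, with all leafwise derivatives continuous. Leafwise smoothings form a space $\Sm^u$.

For $\sigma\in\Sm^u$, let $G_\sigma$ be the space of maps $f=L+v$, with $v\colon M\to E^u$ continuous, that are leafwise diffeomorphisms for $\sigma$. It carries the topology of uniform convergence of $v$ and of all leafwise derivatives. We call $f$ \emph{expanding} if some iterate stretches all vectors tangent to the leaves by a factor greater than $1$, for some leafwise metric. Expanding maps form an open subset $X_\sigma\subset G_\sigma$. Let $\cS^u\subset\Sm^u$ consist of those $\sigma$ with $L\in X_\sigma$. Define $\cS^s$ in the same way, using $L^{-1}$ and $E^s$. Statements about $\cS^u$ therefore apply to $\cS^s$ as well.

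\begin{prop}\label{p:split}
Restriction to the two foliations is a weak equivalence $\cS_L\to\cS^u\times\cS^s$.
\end{prop}

\begin{prop}\label{p:reduce}
If $u\ne4$, the homotopy fiber of the scanning map $\cS^u\to\Gamma(E^u)$ through $\sigma$ is weakly equivalent to the homotopy fiber of $X_\sigma\subset G_\sigma$ through $L$.
\end{prop}

\begin{prop}\label{p:orbits}
For $\sigma\in\cS^u$ and $j\ge1$ we have
\[
\pi_j(G_\sigma,X_\sigma,L)\cong\bigoplus_\gamma\pi_{j-1}(\N_\gamma^u).
\]
\end{prop}

\begin{prop}\label{p:exist}
If $u\ne4$, the map $\cS^u\to\Gamma(E^u)$ is surjective on $\pi_0$, and on $\pi_1$ at every base point.
\end{prop}

\begin{prop}\label{p:whitney}
The composition $\cS_L\to\Gamma_L\to\Gamma(\R^n)$ is homotopic to the map given by scanning along $\R^n$.
\end{prop}

Propositions~\ref{p:reduce} and~\ref{p:whitney} are proved in Appendix~\ref{A}. Propositions~\ref{p:split}, \ref{p:orbits} and~\ref{p:exist} are proved in Appendices~\ref{B}, \ref{C} and~\ref{Dd}.

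\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:X}]
By Proposition~\ref{p:split}, the scanning map is equivalent to the product of $\cS^u\to\Gamma(E^u)$ and $\cS^s\to\Gamma(E^s)$. Proposition~\ref{p:exist} gives~(1), and Propositions~\ref{p:reduce} and~\ref{p:orbits} give~(2). The components of $\cS_L$ over a given component of $\Gamma_L$ are the orbits of $\pi_1(\Gamma_L)$ on $\pi_0(F)$. This action is trivial because surjectivity on $\pi_1$ holds at every base point.

For $n\ne4$, the map $\Sm(M)\to\Map(M,Y(\R^n))$ is a weak equivalence~\cite[Essay~V]{KS}. By $(*)$ and Proposition~\ref{p:whitney}, the map $\Xh\to\mathcal F_L$ is then a homotopy base change of $\cS_L\to\Gamma_L$. Properties~(1) and~(2) pass to base changes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:iso}]
By Fact~\ref{f:iso}, a model for $\Sm(M)^{hL}\simeq\Gamma(\R^n)$ is the space of triples consisting of a smoothing $\sigma$, a $\sigma$-diffeomorphism $g$, and a path of homeomorphisms from $g$ to $L$.

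Suppose that $f$ is smoothly isotopic to an Anosov diffeomorphism $hLh^{-1}$. The triple defined by this isotopy is connected to a point of $\cS_L$. Its class is a Whitney sum by Proposition~\ref{p:whitney}.

Conversely, suppose that the class is a Whitney sum. By Theorem~\ref{t:main}(1) and Proposition~\ref{p:whitney}, there is a path $(\sigma_t,g_t)$ from $(\sigma,h^{-1}fh)$ to $(\sigma_1,L)$ with $\sigma_1\in\cS_L$. Write $\sigma_t$ as the pullback of the standard smoothing by $h_t$, with $h_0=h$. Then $h_tg_th_t^{-1}$ is a path of diffeomorphisms from $f$ to an Anosov diffeomorphism.

If $n\ge6$, the map $Y_{n-1}\to Y_n$ is $(n+1)$-connected. Since $\dim M_L=n+1$, every class is then a Whitney sum when $\min(u,s)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bundle}]
Crowley, Schick and Steimle~\cite[Corollary~1.2]{CSS} found a non-trivial vector bundle of rank $11$ over $S^{17}$ that is trivial as a topological $\R^{11}$-bundle. So some $c\in\pi_{17}(Y_{11})$ has non-zero image in $\pi_{17}BO(11)$.

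Using blocks of sizes $2$ and $3$, choose hyperbolic automorphisms $L_1$ of $\mathbb T^{17}$ and $L_2$ of $\mathbb T^5$ with unstable dimensions $8$ and $3$. Replace them by their squares, and put $L=L_1\times L_2$. Then $u=s=11$, and the bundles with fiber $Y_{11}$ over $M_L$ are trivial. The circle through $0$ in the mapping torus of $L_1$ has trivial normal bundle. Collapsing the complement of a tubular neighborhood gives a map $M_L\to S^{17}$ of degree one on $\mathbb T^{17}$. Compose it with $(c,-c)$. By Theorem~\ref{t:main}(1), the resulting class in $\pi_0(\Gamma_L)$ comes from some $\sigma\in\cS_L$.

The two stabilizations $Y_{11}\to Y_{22}$ differ by the action of an element of $SO(22)$, so they are homotopic. Hence the Whitney sum of our class is trivial. By Proposition~\ref{p:whitney}, $\sigma$ is isotopic to the standard smoothing.

The invariant bundles of $(L,\sigma)$ restrict on $\mathbb T^{17}$ to pullbacks of non-trivial bundles under a collapse map $\mathbb T^{17}\to S^{17}$. The attaching map of the top cell of a torus has null-homotopic suspension. So these pullbacks are non-trivial, by the Puppe sequence.
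\end{proof}

\begin{remarks}\
\begin{enumerate}
\item For $n=2$ the spaces $Y_1$ and $\N_1^\pm$ are contractible. We get $\Xh\simeq\Diff_0(M)$, in agreement with~\cite{FG14}.
\item In high dimensions the local terms do not vanish. The boundary of a disc in $\N_d^+$ projects to a non-separating sphere in $(\R^d\setminus0)/A_+=S^1\times S^{d-1}$. For large $d$ this manifold has infinitely many isotopy classes of diffeomorphisms~\cite{HS}, and only finitely many of them preserve a fiber sphere. The image of a fiber under any diffeomorphism lifts to the boundary of a trapping disc. So $\pi_0(\N_d^+)$ is infinite. See~\cite{BG} for more on these spaces of spheres.
\item The decomposition over periodic orbits resembles the role of closed geodesics in the foliated control theory of Farrell and Jones~\cite{FJ86}. We do not use that theory.
\item Propositions~\ref{p:split} and~\ref{p:orbits} hold in all dimensions. Dimension $4$ is excluded only where smoothing theory is used. We do not treat other infranilmanifolds, and we do not compute the boundary maps of the exact sequence in higher degrees.
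\end{enumerate}
\end{remarks}

\appendix

\section{Proofs of Propositions~\ref{p:reduce} and~\ref{p:whitney}}\label{A}

\subsection{Conventions}\label{conv}
Fix $\lambda>1$ and Euclidean norms with $|La|\ge\lambda|a|$ on $E^u$ and $|Lb|\le\lambda^{-1}|b|$ on $E^s$. Write $x=x^u+x^s$ for $x\in\R^n$. The letter $\D$ denotes a parameter disc $\D^j$. Let $H$ be the group of homeomorphisms of $M$ of the form $\id+v$ with $v\colon M\to E^u$ continuous, topologized by uniform convergence of $v$.

Partitions of unity, Riemannian metrics and smooth approximation work for leafwise smoothings as they do for manifolds. Approximation can be done relative to a closed union of leaves. By compactness, Riemannian and Euclidean distances in the leaves are small together and bounded together.

Given $\sigma\in\Sm^u$, choose a leafwise smooth map
\[
\iota^u=(\alpha,\iota)\colon\R^n\to E^u\times\R^m
\]
such that $\alpha(x)-x^u$ and $\iota$ are $\Z^n$-periodic, and $\iota$ is injective on $M$ and immerses every leaf. Then $Q^u(x)=\iota^u(x+E^u)$ is a properly embedded submanifold. By compactness these submanifolds have tubular neighborhoods of uniform size, and they depend uniformly continuously on $x$ in the $C^\infty$ topology.

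\subsection{Four facts}

\begin{fact}\label{f:iso}
A family $\sigma_{z,t}$ in $\Sm^u$ over $B\times[0,1]$, with $B$ compact, has the form $(\varphi_{z,t})_*\sigma_{z,0}$ with $\varphi_{z,t}\in H$ continuous and $\varphi_{z,0}=\id$. If the family is independent of $t$ for $z$ in a finite set, we can take $\varphi_{z,t}=\id$ for those $z$. The same holds for $\Sm(M)$ and $\Top_0(M)$.
\end{fact}

\begin{proof}
Choose $\iota^u$ continuously in $(z,t)$, and independently of $t$ for $z$ in the finite set. For $t'$ close to $t$, the nearest point projections $Q^u_{z,t}(x)\to Q^u_{z,t'}(x)$ are diffeomorphisms and define an element of $H$. Compose finitely many of these. For $\Sm(M)$ use embeddings of $M$.
\end{proof}

\begin{fact}\label{f:H}
The group $H$ is weakly contractible.
\end{fact}

\begin{proof}
Conjugation by $L^{-q}$ is an automorphism of $H$ which replaces $v$ by $L^{-q}v\circ L^q$. So it suffices to contract compact families that are very close to the identity. We do this one foliation chart at a time.

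Suppose that the family is already the identity near a compact set $C$. Take a product cubulation of the next chart, so fine that the family is the identity near all cubes meeting $C$. Treat the other cubes $I\times I'$ in order of dimension, where $I$ lies in a plaque and $I'$ in a transversal. In each plaque apply the Edwards--Kirby deformation~\cite[Theorem~5.1]{EK} to a thin neighborhood of $I$, relative to a neighborhood of $\partial I$. This deformation makes small embeddings the identity near $I$, depends continuously on the embedding, and fixes the inclusion. Hence it is stationary near $I\times\partial I'$. Damp its time parameter in the transverse directions normal to $I'$. Finitely many such steps, each keeping the family small, deform it to the identity.
\end{proof}

\begin{fact}\label{f:conj}
For $f=L+v\in G_\sigma$, the map
\[
\pi_f=\id+\sum_{i\ge0}L^{-i-1}v\circ f^i
\]
is the unique map satisfying $\pi_ff=L\pi_f$ that differs from the identity by a continuous $E^u$-valued function. If $f$ is expanding, then $\pi_f\in H$.
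\end{fact}

\begin{proof}
The first assertion follows by solving the equation. The map $\pi_f$ is onto each leaf, being at bounded distance from the identity. Two points with the same image lie in one leaf, and their forward orbits stay a bounded distance apart. If $f$ is expanding, the points coincide.
\end{proof}

Next let $\Omega$ be a compact space with a free action of $E^u$, covered by charts of the form (polyhedron)$\times$(ball in $E^u$) in which the action is by translation. Let $\Omega_0$ be a closed union of leaves, given in the charts by subpolyhedra. Leafwise smoothings of $\Omega$ and their scans are defined as before.

\begin{fact}\label{f:KS}
Let $u\ne4$. Let $\sigma_0$ be a leafwise smoothing of $\Omega_0$, and let $c\colon\Omega\to Y(E^u)$ extend its scan. Then $\sigma_0$ extends to a leafwise smoothing of $\Omega$ whose scan is homotopic to $c$ relative to $\Omega_0$. In particular, scanning is a weak equivalence from the space of leafwise smoothings of $\Omega$ to $\Map(\Omega,Y(E^u))$.
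\end{fact}

\begin{proof}
We use the classification theorem of Kirby and Siebenmann~\cite[Essay~V, \S\S1--2]{KS} in its relative form. Let $O\subset E^u$ be open, $C\subset O$ closed, and $\tau$ a simplex. Suppose that a family of smoothings is given on $\partial\tau\times O$ and near $\tau\times C$, together with a homotopy from its scan to a map defined on all of $\tau\times O$. The theorem says that the family and the homotopy extend over $\tau\times O$, unchanged on $\partial\tau\times O$ and near $\tau\times C$.

We proceed one chart at a time. Suppose that the smoothing and the homotopy are constructed on $\Omega_0$ and near a compact set $C'$. In the next chart $B\times O$, triangulate $B$ finely, with $\Omega_0$ given by a subcomplex. For each simplex $\tau$, let $C_\tau$ be the projection to $O$ of the part of $C'$ over the closed star of $\tau$. If the triangulation is fine enough, the data are defined near $\tau\times C_\tau$. The sets $C_\tau$ grow on passing to faces. So we can apply the theorem to the simplices outside the subcomplex in order of dimension. The result agrees with the old data near $C'$, which completes the step.

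For the last assertion, apply the first to the pair $(\D\times\Omega,\partial\D\times\Omega)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:reduce}}\label{Phi}
Let $\Phi$ be the space of pairs $(\sigma,f)$ with $\sigma\in\Sm^u$ and $f\in G_\sigma$. Let $\Phi_{\exp}\subset\Phi$ be the subspace where $f$ is expanding. By Fact~\ref{f:conj}, the map $(\sigma,f)\mapsto((\pi_f)_*\sigma,\pi_f)$ is an isomorphism $\Phi_{\exp}\cong\cS^u\times H$. By Fact~\ref{f:H}, the inclusion $\cS^u\to\Phi_{\exp}$, $\sigma\mapsto(\sigma,L)$, is a weak equivalence.

The map
\[
H\times\Sm^u\to\Sm^u\times\Sm^u,\qquad(\varphi,\sigma)\mapsto(\sigma,\varphi_*\sigma),
\]
is a Kan fibration. Indeed, Fact~\ref{f:iso} makes both families over a simplex constant, and a family of diffeomorphisms over a horn extends by retraction. Since $H$ is weakly contractible, this fibration is a model for the path space of $\Sm^u$. Writing $f=\varphi L$, we see that $\Phi$ is its pullback under $\sigma\mapsto(L_*\sigma,\sigma)$. Together with Fact~\ref{f:KS}, this gives
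\begin{equation}\label{eq:Phi}
\Phi\simeq(\Sm^u)^{hL}\simeq\Gamma(E^u),
\end{equation}
compatibly with the maps from $\cS^u$.

Finally, by Fact~\ref{f:iso}, both $\Phi_{\exp}$ and $\Phi$ fiber over $\Sm^u$, with fibers $X_\sigma$ and $G_\sigma$. So the inclusions $\Phi_{\exp}\subset\Phi$ and $X_\sigma\subset G_\sigma$ have equivalent homotopy fibers.\qed

\subsection{Proof of Proposition~\ref{p:whitney}}
Let $\mathcal Y\subset Y(\R^n)$ consist of the germs with two properties. The discs $a+E^s$ are smooth submanifolds depending continuously on $a\in E^u$ in the $C^\infty$ topology, and $E^u$ is a smooth submanifold transverse to them. By the stable manifold theorem, the scan of any $\sigma\in\cS_L$ takes values in $\mathcal Y$. The product map $Y(E^u)\times Y(E^s)\to\mathcal Y$ is a section of restriction to the two axes, and both maps commute with $L$. So it suffices to show that the product map is a weak equivalence.

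Take a family in $\mathcal Y$ over $\D$ that consists of products near $\partial\D$. After a family of product coordinate changes, the smoothings of the axes are linear. Choose smooth charts that are the identity on both axes, and are the identity near $\partial\D$. Such charts can be patched by convex combination. Each chart has the form
\[
(a,b)\mapsto\big(\xi(a,\beta(a,b)),\ \beta(a,b)\big),
\]
where the graph of the smooth map $\xi(a,\cdot)$ is the image of $a+E^s$, and $\beta(a,\cdot)$ is a homeomorphism germ. Replace $\xi(a,\beta)$ by $\xi(a,t\beta)$ and let $t$ decrease from $1$ to $0$. Then do the same with $\beta(ta,b)$. This deforms the chart to the identity. The corresponding smoothings stay in $\mathcal Y$ and do not change near $\partial\D$.\qed

\section{Proof of Proposition~\ref{p:split}}\label{B}

Let $(\sigma^u_z,\sigma^s_z)$, $z\in\D$, be a family in $\cS^u\times\cS^s$ which is induced near $\partial\D$ by a family $\sigma_z\in\cS_L$. We allow $\D$ to be a point. We must extend $\sigma_z$ from $\partial\D$ to $\D$ so that the induced family is homotopic to the given one relative to $\partial\D$. All constructions below are continuous in $z$ and all estimates are uniform, so we omit $z$.

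The idea is to read the unstable coordinate in the far future and the stable coordinate in the far past. The two then become almost independent.

\subsection*{Step 1: an approximate product}
Choose $\iota^u$ and $\iota^s$ as in~\S\ref{conv}. Using a partition of unity in $z$, arrange that they are $\sigma$-smooth for $z\in\partial\D$. Let $V$ be the product of their target spaces. For a large integer $q$ put
\begin{gather*}
J(x)=(\iota^u(L^qx),\iota^s(L^{-q}x))\in V,\qquad Q(x)=Q^u(L^qx)\times Q^s(L^{-q}x),\\
\|v\|_q=\max(|L^qv^u|,|L^{-q}v^s|).
\end{gather*}
The map $J$ is equivariant for an action of $\Z^n$ on $V$ by translations. Parametrize $Q(x)$ by
\[
J_x(v)=\big(\iota^u(L^qx+L^qv^u),\ \iota^s(L^{-q}x+L^{-q}v^s)\big).
\]
For the norm $\|\cdot\|_q$, the maps $J_x$ and their inverses have a modulus of continuity independent of $x$ and $q$. The map $L$ induces diffeomorphisms
\[
L_x\colon Q(x)\to Q(Lx),\qquad J_x(v)\mapsto J_{Lx}(Lv).
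\]
These are products of a uniformly expanding and a uniformly contracting map, and their derivatives are bounded independently of $q$.

If $\|v\|_q\le R$, then $|L^qv^s|$ and $|L^{-q}v^u|$ are at most $\lambda^{-2q}R$. So, as $q\to\infty$, uniformly in $x$ and in $\|v\|_q\le R$,
\begin{equation}\label{eq:close}
\begin{gathered}
|J(x+v)-J_x(v)|\to0,\\
\text{the $C^\infty$ distance from $(Q(x+v),L_{x+v})$ to $(Q(x),L_x)$ tends to $0$.}
\end{gathered}
\end{equation}
Also $|J(x+v)-J(x)|\ge\|v\|_q-\mathrm{const}$. Hence, up to errors tending to $0$, the distances $|J(x)-J(y)|$ and $\|x-y\|_q$ are small together and bounded together.

An \emph{$\eps$-model} consists of a $\Z^n$-invariant properly embedded submanifold $Z$ of $V$ and a smooth map $g\colon Z\to Z$, equivariant with respect to $L\colon\Z^n\to\Z^n$. We require that $Z$ lie within $\eps$ of $J(\R^n)$. We also require that, in the unit ball about each $J(x)$, it be a normal graph over $Q(x)$ of $C^1$ size at most $\eps$, and that $g$ be $\eps$-close to $L_x$ in $C^1$.

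\subsection*{Step 2: $\eps$-models exist for large $q$}
We use an averaging construction similar to that of~\cite{FMN}. Let $p_x$ be the nearest point projection to $Q(x)$. Fix a small $r_0$, independent of $q$, and a smooth function $\chi\ge0$ equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. For $w$ within $r_0/2$ of $J(\R^n)$ put
\begin{gather*}
\mu(w,x)=\frac{\chi(|w-J(x)|)}{\int\chi(|w-J(y)|)\,dy},\\
\Pi(w)=\int\mu(w,x)\,p_x(w)\,dx,\qquad\Psi(w)=\int\mu(w,x)\,L_xp_x(w)\,dx.
\end{gather*}
By Step~1, the denominator and the volume of the support of $\mu(w,\cdot)$ are both comparable to the volume of the unit ball of $\|\cdot\|_q$. So the $w$-derivatives of $\mu$ have $L^1$ norms bounded independently of $q$. By~\eqref{eq:close}, near $J(x)$ the maps $\Pi$ and $\Psi$ are $C^\infty$-close to $p_x$ and $L_xp_x$.

In particular, $D\Pi(w)$ has $n$ eigenvalues near $1$ and the others near $0$. Let $P(w)$ be the spectral projection for the latter, and put
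\[
Z=\{w:\ P(w)(w-\Pi(w))=0\}.
\]
With $p_x$ in place of $\Pi$, this section of the bundle $\operatorname{im}P$ would vanish transversally along $Q(x)$. So $Z$ is a submanifold which is $C^\infty$-close to $Q(x)$ near $J(x)$. Let $g$ be $\Psi$ followed by the nearest point projection to $Z$. Then $(Z,g)$ is an $\eps$-model, with $\eps\to0$ as $q\to\infty$.

\subsection*{Step 3: a model defines a point of $\cS_L$}
Let $\eps$ be small and $q$ large. The map $g$ is bijective from a ball of definite size about each $J(x)$ onto a neighborhood of definite size of $J(Lx)$. By Step~1, points with the same image are close to each other. Hence $g$ is a diffeomorphism. By the cone criterion it is Anosov on the compact manifold $Z/\Z^n$, with uniform shadowing and expansivity constants.

The points of $Z$ nearest to $J(L^ix)$ form a pseudo-orbit of $g$. Let $h(x)$ be the point that shadows it. Then $h\colon\R^n\to Z$ is continuous, equivariant and close to $J$, and $hL=gh$. If $h(x)=h(y)$, then $\|L^i(x-y)\|_q$ is bounded for $i\in\Z$, so $x=y$.

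Conversely, every orbit of $g$ is close to a sequence $J(x_i)$ with $\|x_{i+1}-Lx_i\|_q$ small. The hyperbolicity constants of $L$ for $\|\cdot\|_q$ do not depend on $q$, so $(x_i)$ is shadowed by an orbit of $L$. By expansivity, $h$ maps this orbit to the given one.

Thus $h$ induces a homeomorphism $M\to Z/\Z^n$. Pulling back by it gives a smoothing $\sigma'\in\cS_L$.

\subsection*{Step 4: comparison along the leaves}
The map $h$ takes the leaf $x+E^u$ to an unstable manifold of $g$. Near $h(x)$, the tangent spaces of this manifold are close to those of $Q^u(L^qx)\times\{\mathrm{pt}\}$. Define $\kappa(x)\in L^qx+E^u$ by requiring that $\iota^u(\kappa(x))$ be the point of $Q^u(L^qx)$ nearest to the first component of $h(x)$.

Then $\kappa$ is a leafwise local diffeomorphism from $\sigma'^u$ to $\sigma^u$, at bounded distance from $L^q$. So it is a leafwise diffeomorphism. Since $g$ is $C^1$-close to the maps $L_x$, the map $\kappa L\kappa^{-1}$ is leafwise $C^1$-close to $L$ for $\sigma^u$.

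Geodesic interpolation in the leaves gives a path $f_t\in X_{\sigma^u}$ from $L$ to $\kappa L\kappa^{-1}$. By uniqueness in Fact~\ref{f:conj}, $\pi_{f_1}=L^q\kappa^{-1}$. Therefore $(\pi_{f_t})_*\sigma^u$ is a path in $\cS^u$ from $\sigma^u$ to $\sigma'^u$. In the same way we get a path from $\sigma^s$ to $\sigma'^s$. These paths depend continuously on the model.

\subsection*{Step 5: the boundary}
Let $z\in\partial\D$. Now $J$ is smooth for $\sigma$. It maps an unstable vector $v$ to $(D\iota^uDL^qv,D\iota^sDL^{-q}v)$, whose second component is exponentially smaller than the first. The analogous statement holds for stable vectors. So $J$ is an immersion with tangent spaces close to those of the $Q(x)$. By~\eqref{eq:close}, $p_xJ(x+\cdot)$ is a local diffeomorphism which is $C^0$-close to the homeomorphism $J_x$ on large balls. Counting degrees shows that $J(\R^n)$ is a graph over $Q(x)$ near $J(x)$. The same formula for $DJ$ shows that $JLJ^{-1}$ is $C^1$-close to $L_x$.

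Hence $(J(\R^n),JLJ^{-1})$ is an $\eps$-model for large $q$. For this model $h=J$, $\sigma'=\sigma$ and $\kappa=L^q$, so the paths of Step~4 are constant.

This model is a normal graph of small $C^1$ size over the model $(Z,g)$ of Step~2. Scale the normal field, and interpolate geodesically between the two maps regarded as maps of $Z$. This joins the two models through $C\eps$-models, with $C$ a uniform constant. Attach these paths to $\D$ along a collar. Step~3 gives the required extension of $\sigma_z$, and Step~4 gives the required homotopy relative to the boundary.\qed

\section{Proof of Proposition~\ref{p:orbits}}\label{C}

We fix $\sigma\in\cS^u$ and a leafwise metric, and write $G=G_\sigma$ and $X=X_\sigma$. Given a family $f_z\in G$ over $\D$ which is expanding on $\partial\D$, we will let the parameter $z$ depend on the point of $M$. Along most of every orbit the parameter will stay near $\partial\D$, so that the new map expands on average. This is impossible only on short periodic orbits, where we meet the obstructions.

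\subsection{The local model}
A diffeomorphism of a manifold is a \emph{source} if it has a hyperbolic repelling fixed point to which all backward orbits converge. Put $\E=\Emb(\D^u,\inte\D^u)$. Let $\E_c\subset\E$ consist of the embeddings with a hyperbolic attracting fixed point that attracts all of $\D^u$.

\begin{fact}\label{f:lift}
Let $F$ be a diffeomorphism of a $u$-manifold, and let $B=\delta(\D^u)$ be an embedded disc which meets every backward orbit and satisfies $F^{-1}B\subset\inte B$. Put $e=\delta^{-1}F^{-1}\delta$. Then $F$ is a source if and only if $e\in\E_c$. Every homotopy of $e$ in $\E$ is induced by replacing $F$ with $F\psi^{-1}$, for an isotopy $\psi$ supported in $\inte B$. This holds in families, relative to a subpolyhedron of parameters. The maps $F\psi^{-1}$ satisfy the same hypotheses as $F$.
\end{fact}

This follows from the isotopy extension theorem. For the last sentence, note that backward orbits are unchanged until they enter $B$.

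\begin{lemma}\label{l:local}
Let $e_*\in\E_c$ be a linear map of norm less than $1$, with determinant of sign $\pm$. The homotopy fiber of $\E_c\subset\E$ through $e_*$ is weakly equivalent to $\N_u^\pm$. Moreover $\pi_1(\E_c,e_*)\to\pi_1(\E,e_*)$ is onto.
\end{lemma}

\begin{proof}
The derivative at $0$ gives equivalences from $\E$ and from $\Emb(\D^u,\R^u)$ to $GL_u$. The invertible linear maps of norm less than $1$ lie in $\E_c$, and their inclusion in $GL_u$ is an equivalence. This proves the second assertion and allows us to take $e_*=A_\pm^{-1}$.

Let $\mathcal K$ be the space of inverses of sources of $\R^u$. Translating the fixed point to $0$ and rescaling shows that the derivative also gives $\mathcal K\simeq GL_u$. Let
\[
\mathcal T\subset\mathcal K\times\Emb(\D^u,\R^u)
\]
consist of the pairs $(g,\delta)$ with $g\delta(\D^u)\subset\inte\delta(\D^u)$. We compute the homotopy fiber of this inclusion in two ways.

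The projection $\mathcal T\to\Emb(\D^u,\R^u)$ is a fibration, by isotopy extension. Its fiber over the standard disc is $\mathcal K'=\{g\in\mathcal K:g\D^u\subset\inte\D^u\}$. By Fact~\ref{f:lift}, restriction $\mathcal K'\to\E_c$ is a fibration. It is onto, because every element of $\E$ is isotopic to a linear one. Two elements $g,g'$ of one fiber are conjugate by a unique diffeomorphism equal to the identity on $\D^u$, namely $\lim g'^{-m}g^m$. The group of such diffeomorphisms is contractible, so $\mathcal K'\simeq\E_c$. Hence the homotopy fiber in question is that of $\E_c\subset\E$.

The projection $\mathcal T\to\mathcal K$ is also a fibration. Indeed, in a family the closed manifolds $(\R^u\setminus\mathrm{Fix}\,g)/g$ form a smooth bundle. The sphere $\delta(\partial\D^u)$ embeds in such a manifold and can be carried along by a trivialization. It remains disjoint from its images under $g$, and $\delta$ follows by isotopy extension. So the homotopy fiber is also that of the inclusion
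\[
\{\delta:\ \delta(\D^u)\subset\inte A_\pm\delta(\D^u)\}\subset\Emb(\D^u,\R^u)\simeq GL_u.
\]
On the left-hand space, the map $\delta\mapsto(\delta^{-1}(0),D\delta(\delta^{-1}(0)))$ to $\inte\D^u\times GL_u$ is a fibration, as one sees by reparametrizing $\delta$. Its fiber is $\N_u^\pm$.
\end{proof}

\subsection{The invariants}
Let $\gamma$ be the orbit of a point $p$ of least period $k$. Let $W=p+E^u$, with the smoothing given by $\sigma$. Then $A=L^k|_W$ is a source. In a smooth chart at $p$, take a small ellipsoid $B_0$ adapted to $D_pA$. Interpolate radially between $B_0$ and $AB_0$, and iterate. This gives an increasing family of discs $B_t=\delta_t(\D^u)$, $t\ge0$, with $B_{t+1}=AB_t$. We take $\delta_0$ linear in the chart.

The discs $B_t$ exhaust $W$, and the Euclidean distance from $A^{-1}B_t$ to $W\setminus B_t$ tends to infinity. So if a diffeomorphism $F$ of $W$ is within distance $C$ of $A$, then $F$ and $B_t$ satisfy the hypotheses of Fact~\ref{f:lift} for all $t\ge t(C)$. Put
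\[
e_t(F)=\delta_t^{-1}F^{-1}\delta_t\in\E.
\]

For $f\in G$, the return map $f^k|_W$ is at bounded distance from $A$. It is a source if $f\in X$. Thus a family $f_z$ over $(\D,\partial\D)$ in $(G,X)$ gives a family $e_t(f_z^k|_W)$ in $(\E,\E_c)$, whose homotopy class is independent of large $t$. We say that the family is \emph{unobstructed at $\gamma$} if this local family can be deformed into $\E_c$ relative to $\partial\D$. This property is invariant under homotopies of maps of pairs.

The path $e_t(A)$ lies in $\E_c$, and $e_0(A)$ is $C^1$-close to a linear contraction. Transporting base points along this path and using Lemma~\ref{l:local}, we get maps
\[
o_\gamma\colon\pi_j(G,X,L)\to\pi_j(\E,\E_c)\cong\pi_{j-1}(\N_\gamma^u).
\]
They are homomorphisms for $j\ge2$. We will show that together they give the isomorphism of Proposition~\ref{p:orbits}.

\subsection{Keeping the parameter near the boundary}
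Let $f_z$ be a family over $(\D,\partial\D)$ in $(G,X)$. Since $X$ is open, we may assume that it is smooth in $z$. For a leafwise smooth function $\theta\colon M\to\D$, put $f_\theta(x)=f_{\theta(x)}(x)$.

Given $\eta>0$, a \emph{step with parameter $z$} is a leafwise derivative $D_xf_\theta$, where $\theta(x)=z$ and $\|d_x\theta\|\le\eta$. Steps are \emph{consecutive} if each starts at the point where the previous one ends. There are constants $K,\ell,\eta$ such that:
\begin{enumerate}
\item[(a)] every step multiplies the length of every vector by at least $2^{-K}$;
\item[(b)] any $\ell$ consecutive steps, with parameters within $\eta$ of a single point of $\partial\D$, at least double the length of every vector.
\end{enumerate}
Indeed, choose $\ell$ so that $Df_z^\ell$ triples all lengths for $z\in\partial\D$, and then choose $\eta$ by continuity. The constants depend only on this $\ell$, on a bound for $(Df_z)^{-1}$, and on bounds for the derivatives of order at most two of $(z,x)\mapsto f_z(x)$.

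If $\|d\theta\|\le\eta$ everywhere, then $f_\theta$ is a proper local diffeomorphism between leaves, by~(a). Hence $f_\theta\in G$.

\begin{lemma}\label{l:sweep}
There are constants $N,C$ and a Lipschitz map $\Theta\colon\D\times\R\to\D$, depending only on $K,\ell,\eta$ and $\dim\D$, with the following properties. First, $\Theta(z,t)=z$ for $z\in\partial\D$. Second, let $z\in\D$, and let $t_1,\dots,t_m$ satisfy $t_{i+1}=t_i+1$ except at indices that are at least $N$ apart. Then any $m$ consecutive steps, the $i$th of which has parameter within $\eta/4$ of $\Theta(z,t_i)$, expand all vectors by at least $2^{m/(2\ell)-C}$.
\end{lemma}

\begin{proof}
Let $\Lambda\colon\R\to[-1,1]$ be the triangle wave of period $4$ with slopes $\pm1$. For small $\alpha,\zeta>0$, put $c(t)=(\Lambda(\alpha t)/2,0,\dots,0)\in\D$. If $|z-c(t)|\ge\zeta$, let $\Theta(z,t)$ be the radial projection of $z$ from $c(t)$ to $\partial\D$. Extend conically over the ball of radius $\zeta$ about $c(t)$. The Lipschitz constant of $\Theta$ in $t$ is $O(\alpha/\zeta)$. Given $\zeta$, choose $\alpha\le\zeta/\ell$ so small that $\Theta$ changes by at most $\eta/2$ when $t$ changes by at most $\ell$.

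Divide the steps into blocks of length $\ell$. Call a block good if it contains no exceptional index and $|z-c(t_i)|\ge\zeta$ at its first index. By~(b), a good block doubles all vectors.

In each period of $\Lambda$, the inequality $|z-c|<\zeta$ holds on at most two intervals, each of length at most $4\zeta$. Successive blocks advance the argument of $\Lambda$ by $\alpha\ell\le\zeta$. So a run of $m'$ steps without exceptional indices contains at most
\[
\frac{10\zeta}{\alpha\ell}\Big(\frac{\alpha m'}4+2\Big)
\]
bad blocks. The total number of bad blocks is therefore at most
\[
\Big(\frac{5\zeta}2+\frac{20\zeta}{\alpha N}+\frac\ell N\Big)\frac m\ell+\mathrm{const}.
\]
Choose $\zeta$ small and then $N$ large, so that the bracket is less than $1/(2K\ell+2)$. By~(a), a bad block multiplies lengths by at least $2^{-K\ell}$. The estimate follows.
\end{proof}

\begin{lemma}\label{l:long}
The family $f_z$ is unobstructed at every orbit of period $k>2\ell C$.
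\end{lemma}

\begin{proof}
The return map is a composition of $k$ maps between leaves. Replace the parameter $z$ in the $i$th map by $(1-\tau)z+\tau\Theta(z,i)$, $0\le\tau\le1$. This is a homotopy relative to $\partial\D$ through diffeomorphisms of $W$ at bounded distance from $A$. For $\tau=1$ the composition expands all vectors by a factor greater than $1$, by Lemma~\ref{l:sweep}. So it is a source.
\end{proof}

\subsection{Gluing in corrections at the short orbits}
Let $P$ be a finite invariant set containing all periodic points of period at most $N$. Suppose that we are given diffeomorphisms $\psi_{z,\tau}$ of the leaves through $P$, for $(z,\tau)\in\D\times[0,1]$, with a common compact support and with $\psi_{z,0}=\id$. Let $\D_0\subset\D$ be closed. Assume that for $z\in\D_0$ the return maps of $f_z\psi_{z,1}^{-1}$ on these leaves are sources. We will construct maps $f'_z\in G$ that are expanding for $z\in\D_0$.

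The construction has three parameters, chosen in this order: a large radius $R$, a small radius $\rho$, and a large integer $q$. Put
\[
V_\rho=\{p+a+b:\ p\in P,\ a\in E^u,\ b\in E^s,\ |a|,|b|\le\rho\}.
\]
For small $\rho$ this is a disjoint union of embedded boxes. Hence so is $L^qV_{3\rho}$, which is long along the leaves and thin across them. We use the coordinates $p+a+b$ on it too.

We need two time functions. Choose a continuous function $r\colon E^u\setminus0\to\R$ with $r(La)=r(a)+1$. By this relation, the oscillation of $r$ on balls of a fixed radius tends to $0$ at infinity.

The second function comes from the tower theorem of Bonatti and Crovisier~\cite[Th\'eor\`eme~3.1]{BC}. Since all periodic orbits of $L$ are hyperbolic, it gives an open set $U$ such that $U,LU,\dots,L^NU$ are disjoint and every orbit outside $P$ meets $U$. By compactness there is a continuous function $\phi\colon M\to[0,1]$, supported in $U\cup V_\rho$, such that all orbits meet $\{\phi=1\}$ with uniformly bounded gaps. Following Lindenstrauss~\cite{Li}, put
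\[
\nu(x)=\sum_{i\ge0}\ \prod_{l=0}^i\big(1-\phi(L^{-l}x)\big).
\]
The sum has boundedly many non-zero terms, so $\nu$ is continuous. It satisfies $\nu(Lx)=\nu(x)+1$ unless $Lx\in U\cup V_\rho$.

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $q$ so large that $|a|\le3R$ implies $|L^{-q}a|<\rho/2$. On $L^qV_{3\rho}$ put
\[
\beta=\chi(|L^{-q}b|/\rho),\qquad\beta_0=\beta\,\chi(|L^{-q}a|/\rho),\qquad\beta_1=\beta\,\chi(|a|/R).
\]
Extend $\beta_0$ and $\beta_1$ by zero. Define
\[
\theta^0(z,x)=\beta_1z+(\beta_0-\beta_1)\,\Theta(z,r(a))+(1-\beta_0)\,\Theta(z,\nu(L^{-q}x)).
\]
This is a convex combination of points of $\D$, and it equals $z$ when $z\in\partial\D$. Its middle coefficient vanishes for $|a|\le R$.

The function $\beta$ is constant on plaques, and $L^{-q}$ contracts the leaves. So the oscillation of $\theta^0$ on leafwise balls of any fixed radius is as small as we like, provided that $R$ is large and $q$ is large depending on $\rho$. Smooth $\theta^0$ by leafwise convolution at a fixed small scale. We obtain a function $\theta$, close to $\theta^0$, with $\|d\theta\|\le\eta$.

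Next we spread $\psi$ over the nearby plaques. For small $b$, nearest point projection gives a smooth embedding $\kappa_b$ of a neighborhood of the support of $\psi$ into the plaque at height $b$. It is continuous in $b$, and $\kappa_0$ is the inclusion. On the plaque of $L^qV_{3\rho}$ at height $b$ put
\[
\widehat\psi_{z,\tau}=\kappa_b\,\psi_{z,\tau\beta}\,\kappa_b^{-1},
\]
and extend by the identity. For large $R$ and $q$ this is a leafwise diffeomorphism supported in $|a|\le R/3$. Its displacement and its leafwise derivatives are bounded independently of $R,\rho,q$. Finally put
\[
f'_z=f_{\theta(z,\cdot)}\circ\widehat\psi_{z,1}^{\,-1}.
\]

\begin{lemma}\label{l:glue}
For suitable $R$ and $\rho$ and all large $q$, the maps $f'_z$, $z\in\D_0$, are expanding, with constants independent of $q$.
\end{lemma}

\begin{proof}
Let $x_i$ be an orbit of $f'_z$, and let $y_i=\pi_{f'_z}(x_i)$ be the corresponding orbit of $L$. The leafwise distance from $x_i$ to $y_i$ is bounded independently of $R,\rho,q$. So for large $R$ and $q$,
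\[
|\theta(z,x_i)-\theta^0(z,y_i)|\le\eta/4.
\]

Call a maximal run of indices with $y_i\in L^qV_{3\rho}$ a \emph{passage}. During a passage, write $y_i=p_i+a_i+b_i$. Then $a_{i+1}=La_i$ and $b_{i+1}=Lb_i$. Call an index of a passage \emph{transitional} if one of the numbers
\[
|L^{-q}b_i|/\rho,\qquad|L^{-q}a_i|/\rho,\qquad|a_i|/R
\]
lies in $[1/2,3]$. Each of these numbers changes monotonically, by a factor of at least $\lambda$ at each step. So the number of transitional indices in a passage is bounded in terms of $\lambda$. At these indices the contraction is bounded independently of $\rho$ and $q$. The remaining indices of the orbit form runs of three kinds.

\emph{Core runs}, where $|a_i|<R/2$. There is at most one in each passage. Here $\theta=z$ and $\beta=1$. As $q\to\infty$, the map $f'_z$ on these plaques converges in $C^1$ to the map $f_z\psi_{z,1}^{-1}$ of the leaves through $P$. The return maps of the latter are sources, and $\D_0$ is compact. So there is $\ell_1$, depending on $R$, such that every orbit segment of $f_z\psi_{z,1}^{-1}$ of length $\ell_1$ in $\{|a|\le R\}$ triples all vectors. For large $q$, the corresponding segments of $f'_z$ double them.

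\emph{Radial runs}, where $|a_i|>3R$. There is at most one in each passage. Here $\widehat\psi=\id$ and $\theta^0(z,y_i)=\Theta(z,r(a_i))$. Lemma~\ref{l:sweep} applies with $t_i=r(a_i)$ and no exceptional indices.

\emph{Runs outside the passages.} Here $\widehat\psi=\id$ and $\theta^0(z,y_i)=\Theta(z,t_i)$ with $t_i=\nu(L^{-q}y_i)$. Exceptional indices occur only when $L^{-q}y_{i+1}\in U$, so they are at least $N$ apart. Lemma~\ref{l:sweep} applies again.

Therefore there are $c>0$ and $C_1$, depending on $R$ but not on $\rho$ or $q$, such that an orbit segment of length $m$ meeting $m_0$ passages expands all vectors by at least
\[
2^{cm-C_1(m_0+1)}.
\]
An orbit of $L$ leaving $V_{3\rho}$ must first leave a fixed neighborhood of $P$ before it can return. So distinct passages are separated by a time $T(\rho)$ which tends to infinity as $\rho\to0$. Choose $\rho$ with $cT(\rho)\ge2C_1$. The expansion is then at least $2^{cm/2-2C_1}$.
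\end{proof}

\subsection{End of the proof}
By Lemma~\ref{l:long}, the maps $o_\gamma$ define a map to the direct sum.

\emph{Injectivity.} Suppose that a family $f_z$ is unobstructed at every orbit. Let $P$ be the set of periodic points of period at most $N$. Fact~\ref{f:lift} gives isotopies $\psi_{z,\tau}$, supported in one leaf for each orbit in $P$ and equal to the identity for $z\in\partial\D$, which satisfy the above assumption with $\D_0=\D$. Then
\[
f_{(1-\tau)z+\tau\theta(z,\cdot)}\circ\widehat\psi_{z,\tau}^{\,-1},\qquad0\le\tau\le1,
\]
is a homotopy in $G$, relative to $\partial\D$, from $f_z$ to $f'_z$. By Lemma~\ref{l:glue} it ends in $X$. This proves injectivity for $j\ge2$. For $j=1$, apply it to the concatenation of two paths with the same invariants.

\emph{Surjectivity.} Prescribe classes at finitely many orbits. Represent each by a family in $(\E,\E_c)$ whose value at the base point $z_0\in\partial\D$ is $e_0(A)$. By Fact~\ref{f:lift}, this family is $e_0(A\psi_z^{-1})$, with $\psi_z$ supported in $\inte B_0$ and $\psi_{z_0}=\id$. We may take $\psi_z$ smooth in $z$. Since the discs $B_t$ increase, $e_t(A\psi_z^{-1})$ represents the same class for all $t\ge0$.

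Apply Lemma~\ref{l:glue} to the constant family $f_z=L$, with
\[
\psi_{z,\tau}=\psi_{z_0+\tau(z-z_0)},\qquad\D_0=\partial\D,
\]
and with $P$ containing the prescribed orbits. We obtain families $f'_z=L\widehat\psi_{z,1}^{\,-1}$ in $(G,X)$ with $f'_{z_0}=L$. Their displacements, derivative bounds and expansion constants are independent of $q$. By Lemma~\ref{l:long} there is $N_1$, independent of $q$, such that their invariants vanish at all orbits of period greater than $N_1$. We take $N_1$ larger than all periods in $P$.

For each of the finitely many remaining orbits $\gamma$, the invariant depends only on the restriction of $f'_z$ to a compact subset of the leaves through $\gamma$, and this subset is independent of $q$. As $q\to\infty$, the support of $\widehat\psi$ shrinks to a compact subset of the leaves through $P$. So for large $q$ the first compact set meets the support only at height $b=0$, and only if $\gamma\subset P$. Hence $o_\gamma$ is the prescribed class at the prescribed orbits, and is trivial at all others.\qed

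\section{Proof of Proposition~\ref{p:exist}}\label{Dd}

\subsection{Components}
Let $c\in\Gamma(E^u)$. We first realize $c$ on $M\times M$, with the first factor as a parameter and the leaves in the second factor. Then we tilt the leaves and restrict to a subtorus.

\subsection*{Step 1: a formal solution on $M\times M$}
The proof of~\eqref{eq:Phi} applies to $M\times M$ with these leaves and the map $L\times L$, because the group replacing $H$ is $\Map(M,H)$. Let $\mathrm{pr}_1^*c$ be the pullback of $c$ from the first factor.

Fix a ball $\mathcal B\subset\R^n$ which contains $\theta(Lx)-L\theta(x)$ whenever $\theta\colon\R^n\to\R^n$ moves each coordinate by at most $1$. Write $M_L=M\times[0,1]/(x,1)\sim(Lx,0)$. Consider the graph in $M_L$ formed by the circle $0\times[0,1]$ and the straight loops in $M\times0$ from $0$ to the points of $\mathcal B\cap\Z^n$. Since $Y(E^u)$ is connected, we may assume that $c$ is the linear smoothing over this graph.

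Apply Fact~\ref{f:KS}, first at $t=0$ and then over $[0,1]$ relative to its ends. We get leafwise smoothings $\Sigma_{x,t}$ of $M$ with $\Sigma_{Lx,0}=L_*\Sigma_{x,1}$. They are linear over the graph, and their scan represents $\mathrm{pr}_1^*c$. Put $\Sigma_x=\Sigma_{x,0}$.

For $(x,v)\in M\times\mathcal B$, follow the segment $x\times[0,1]$ and then the straight segment from $Lx$ to $Lx+v$. Fact~\ref{f:iso} along these paths gives a continuous family of leafwise diffeomorphisms
\[
g_{x,v}\colon(M,\Sigma_x)\to(M,\Sigma_{Lx+v}),\qquad g_{x,v}\in HL,
\]
with $g_{0,v}=L$ for $v\in\mathcal B\cap\Z^n$. The pair $(\Sigma_x,g_{x,0})$ represents $\mathrm{pr}_1^*c$. Choose leafwise metrics for the $\Sigma_x$, continuous in $x$ and Euclidean at $x=0$. By compactness, the inverses of the derivatives of the $g_{x,v}$ are uniformly bounded.

\subsection*{Step 2: making it expanding}
Fix an irrational number $\omega\in(0,1)$. For $\eta>0$, let $O_\eta\subset M$ be the set where some coordinate is within $\eta$ of $\omega+\Z$. We claim that the frequency of visits of long orbit segments to $O_\eta$ tends to $0$ uniformly as $\eta\to0$.

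Suppose that one coordinate takes the value $\omega$ modulo $\Z$ at all of $x,L^dx,\dots,L^{nd}x$, where $d\ge1$. The Cayley--Hamilton theorem for $L^d$ then gives $\det(I-L^d)\,\omega\in\Z$, which is false. Fix $m$. By compactness, for small $\eta$ no coordinate is within $\eta$ of $\omega+\Z$ along an arithmetic progression of $n+1$ times in a window of length $m$. By Szemer\'edi's theorem~\cite{Sz}, such a window contains $o(m)$ visits to $O_\eta$. This proves the claim.

Choose a continuous map $\theta\colon\R^n\to\R^n$, acting coordinatewise and commuting with integer translations, which moves each coordinate by at most $1$ and takes values in $\Z^n$ outside the preimage of $O_\eta$. Replace $(\Sigma_x,g_{x,0})$ by
\[
\big(\Sigma_{\theta(x)},\ g_{\theta(x),\,\theta(Lx)-L\theta(x)}\big).
\]
The straight homotopy from the identity to $\theta$ shows that the new pair still represents $\mathrm{pr}_1^*c$.

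If neither $x$ nor $Lx$ lies in $O_\eta$, the new map over $x$ is $L$ with the Euclidean metric, so it expands by $\lambda$. At the other points its contraction is bounded independently of $\eta$. By the claim, it is expanding for small $\eta$. Conjugate it to $L\times L$ by Fact~\ref{f:conj}. We obtain a leafwise smoothing of $M\times M$ for which $L\times L$ is expanding, and whose scan represents $\mathrm{pr}_1^*c$.

\subsection*{Step 3: tilting the leaves}
Let $E^u$ act on $\Omega=[0,1]\times M\times M$ by
\[
a\cdot(\eps,x,y)=(\eps,\,x+\eps a,\,y+a).
\]
The map $\widehat L=\id\times L\times L$ is equivariant with respect to $L|_{E^u}$. By Fact~\ref{f:KS}, the smoothing of Step~2 extends from $\{\eps=0\}$ to $\Omega$. Approximate $\widehat L$, by moving its values within leaves, by a leafwise smooth map which agrees with it at $\eps=0$. By continuity, this map is an expanding leafwise diffeomorphism for $\eps\le\eps_0$, if $\eps_0>0$ is small.

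Fact~\ref{f:conj} holds on $\Omega$ with the same proof. It gives a leafwise smoothing of $\{\eps\le\eps_0\}$ for which $\widehat L$ itself is expanding. Its scan represents $\mathrm{pr}_1^*c$ at $\eps=0$, and hence at every $\eps\le\eps_0$.

Take an integer $m\ge1/\eps_0$. The subtorus $\{(1/m,x,mx):x\in M\}$ is an $\widehat L$-invariant union of leaves. Identifying it with $M$ by the coordinate $x$, we get a point of $\cS^u$. Its scan is the restriction of the previous one, up to rescaling $E^u$ by the factor $m$. This rescaling is isotopic to the identity through maps commuting with $L$. Since $\mathrm{pr}_1^*c$ restricts to $c$, we have realized the class of $c$.

\subsection{Loops}
By \S\ref{Phi}, we must show that every loop in $\Phi$ based at $(\sigma,L)$, with $\sigma\in\cS^u$, has trivial image in
\[
\pi_1(\Phi,\Phi_{\exp})\cong\pi_1(G_\sigma,X_\sigma,L).
\]
By Fact~\ref{f:iso}, this image is represented by a path in $G_\sigma$ from $L$ to $\kappa L\kappa^{-1}$, where $\kappa\in H$ is a leafwise diffeomorphism of $\sigma$. By Appendix~\ref{C}, it suffices to show that this path is unobstructed at every periodic orbit.

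On a periodic leaf $W$, the diffeomorphism $\kappa$ is at bounded distance from the identity. It is joined to the identity by diffeomorphisms $\kappa_\tau$ of $W$ of uniformly bounded displacement. To see this, push $\sigma|_W$ forward by the Alexander isotopy of $\kappa$, which has bounded displacement. We get a loop of smoothings of $W$. It is null-homotopic, since the space of smoothings of $W$ is equivalent to the simply connected space $Y_u$. By the theorem that sliced concordance implies small isotopy~\cite[Essay~II, \S2]{KS}, this loop is also induced by a loop of homeomorphisms, based at the identity, that move points by at most $1$. Composing the Alexander isotopy with their inverses gives $\kappa_\tau$.

The maps $\kappa_\tau A\kappa_\tau^{-1}$ are sources at bounded distance from $A$. So the local path in $\E$ can be closed up to a loop by a path in $\E_c$. By the last assertion of Lemma~\ref{l:local}, this loop is homotopic to a loop in $\E_c$. Hence the path is unobstructed.\qed

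\begin{thebibliography}{FJ86}

\bibitem[BC]{BC} C.~Bonatti and S.~Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

\bibitem[BG]{BG} R.~Budney and D.~Gabai, \emph{Knotted $3$-balls in $S^4$}, arXiv:1912.09029.

\bibitem[Ca]{Ca} E.~Cawley, \emph{The Teichm\"uller space of an Anosov diffeomorphism of $T^2$}, Invent. Math. 112 (1993), 351--376.

\bibitem[CSS]{CSS} D.~Crowley, T.~Schick and W.~Steimle, \emph{The derivative map for diffeomorphism of disks: an example}, Geom. Topol. 27 (2023); arXiv:2012.13634.

\bibitem[EK]{EK} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem[FG12]{FG12} F.~T.~Farrell and A.~Gogolev, \emph{Anosov diffeomorphisms constructed from $\pi_k(\mathrm{Diff}(S^n))$}, J. Topol. 5 (2012), 276--292.

\bibitem[FG14]{FG14} F.~T.~Farrell and A.~Gogolev, \emph{The space of Anosov diffeomorphisms}, J. London Math. Soc. 89 (2014), 383--396; arXiv:1201.3595.

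\bibitem[FJ78]{FJ78} F.~T.~Farrell and L.~E.~Jones, \emph{Anosov diffeomorphisms constructed from $\pi_1\mathrm{Diff}(S^n)$}, Topology 17 (1978), 273--282.

\bibitem[FJ86]{FJ86} F.~T.~Farrell and L.~E.~Jones, \emph{$K$-theory and dynamics. I}, Ann. of Math. 124 (1986), 531--569.

\bibitem[FMN]{FMN} C.~Fefferman, S.~Mitter and H.~Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. 29 (2016), 983--1049.

\bibitem[Fr]{Fr} J.~Franks, \emph{Anosov diffeomorphisms on tori}, Trans. Amer. Math. Soc. 145 (1969), 117--124.

\bibitem[GS]{GS} R.~Gu and Y.~Shi, \emph{The Teichm\"uller space of a $3$-dimensional Anosov flow}, arXiv:2602.04249.

\bibitem[Ha]{Ha} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.

\bibitem[HS]{HS} W.~C.~Hsiang and R.~W.~Sharpe, \emph{Parametrized surgery and isotopy}, Pacific J. Math. 67 (1976), 401--459.

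\bibitem[KS]{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[Li]{Li} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES 89 (1999), 227--262.

\bibitem[Ma]{Ma} A.~Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974), 422--429.

\bibitem[Sz]{Sz} E.~Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.

\bibitem[Wa]{Wa} P.~Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory 4 (1970), 327--333.

\end{thebibliography}
\end{document}
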